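# Large Deviations for Annihilating Particles: Membranes, Brownian Spheres and the Boltzmann–Grad Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle, with matching upper and lower bounds on every finite time interval, for particles that annihilate in pairs. It applies to the random walks of Chen and Fan that annihilate across a Lipschitz membrane, to Sznitman's annihilating Brownian spheres in every dimension $d\ge2$, and to ballistic annihilation in the Boltzmann–Grad limit. The rate function is explicit. For Brownian spheres it is the action predicted by macroscopic fluctuation theory, with Smoluchowski's reaction constant. No smallness is assumed, and the lower bound holds at every path. The proof represents the system as a repulsive gas of trajectories, whose free energy is determined by a compactness property of the two-particle problem.

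## 1 Introduction

In a solar cell, positive and negative charges diffuse in two adjacent media and are lost in pairs at the interface. Chen and Fan [CF1] modelled this by two families of $N$ random walks in adjacent Lipschitz domains. They proved propagation of chaos, with a limit given by heat equations coupled through a nonlinear boundary condition. A diffusion version and its Gaussian fluctuations are treated in [CF2, CF3].

In this model the reaction range shrinks to zero while each particle keeps a chance of order one to react. Two older models share this feature: annihilating Brownian spheres, whose law of large numbers is due to Sznitman [Sz], and ballistic annihilation, treated by Matthies and Theil [MT].

These results describe typical behaviour. The next question is how likely it is that the density, or the number of annihilations, differs from its typical value by an amount of order $N$. Physics predicts a probability $e^{-N\mathcal A}$, where the action $\mathcal A$ has a quadratic part for transport and a Poissonian part for reactions; see [EK]. To our knowledge, no large deviation principle has been proved for any of the three models.

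Known results concern other regimes. They cover Glauber–Kawasaki dynamics, where occupation numbers are bounded [JLV, BL], killing that depends on a global average [BFW], and coagulation with a mean-field kernel under a cutoff on cluster sizes [AKLP]. For the elastic hard-sphere gas, [BGSS] gives bounds for short times and regular paths.

Two obstacles recur. First, the microscopic reaction rate must be replaced by a product of densities outside an event of superexponentially small probability, as in [KOV]. Here that rate is quadratic, unbounded and singular. Second, the usual lower bound reaches only regular paths. Extending it to all paths can be very hard [FG], and the predicted answer can be wrong [He]. We remove both obstacles for pair annihilation.

### 1.1 Main results

Consider Brownian spheres of several types on the torus, with diffusivities $D_i$ and initial densities $\bar u_i$. Let $u_i$ be the density of type $i$, and let $J_{ij}=J_{ji}$ be the space-time density of annihilations of type $i$ against type $j$. Theorem 2.5 says that the empirical version of $(u,J)$ satisfies a large deviation principle with rate

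$$
\begin{aligned}
\mathcal A(u,J)={}&\sum_i H(u_i(0)\,|\,\bar u_i)+\sum_i\frac1{4D_i}\inf_{b_i}\iint|b_i|^2u_i\\
&+\frac12\sum_{i,j}\iint\Big(J_{ij}\log\frac{J_{ij}}{\kappa_{ij}u_iu_j}-J_{ij}+\kappa_{ij}u_iu_j\Big).
\end{aligned}\tag{1.1}
$$

Here $H$ is relative entropy and $\kappa_{ij}$ is Smoluchowski's constant. The infimum is over drifts such that, weakly,

$$\partial_tu_i=D_i\Delta u_i-\operatorname{div}(b_iu_i)-\sum_jJ_{ij}.$$

The first two terms have the form found by Dawson and Gärtner [DG] for diffusions without reactions.

**Question.** How much of this depends on the motion or on the mechanism of reaction?

Our main result, Theorem 2.3, shows that very little does. It gives a full large deviation principle for the trajectories of all particles, together with their partners and annihilation times. Its hypotheses involve only two particles. Theorem 2.4 verifies them for the membrane, for Brownian spheres and for ballistic spheres. In the last model the dynamics is deterministic, and the time interval is still arbitrary.

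We assume independent initial positions, and we do not treat reactions with active products. For the membrane, the rate function of the density and flux is given by a dual formula that involves a boundary trace. We reduce that formula to (1.1) only for Brownian spheres.

### 1.2 Key ideas

At the final time, the particles split into survivors and annihilated pairs. These objects form a Poisson process, weighted by the probability that no two of them meet while alive. Such Gibbs representations were introduced for coagulation in [AKLP], where the pair interaction is of order $1/N$. For spheres it is instead a hard-core interaction on a set of measure of order $1/N$, and its limit is singular.

We compute the free energy by inserting the objects one at a time. Suppose that the two-particle contact operator turns weak convergence into strong convergence. We show that the room left for the next object then has its mean-field value, outside a superexponentially unlikely event. One estimate yields both the upper and the lower bound.

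Sequential exposure of independent sets goes back to Kleitman and Winston [KW], and our compactness condition is a form of approximation in the cut norm of Frieze and Kannan [FK]. The closest result to this step is the variational formula of Jenssen, Perkins, Potukuchi and Simkin [JPPS] for independent sets in locally sparse hypergraphs. We do not use it.

Because the gas is repulsive, truncating a density on trajectory space lowers its energy. This extends the lower bound to all paths. For diffusions, compactness follows from a martingale estimate: a bounded function of a trajectory is almost predictable at most times.

Section 2 states the results. Section 3 treats the repulsive gas and Section 4 proves the main theorem. Section 5 verifies its hypotheses, and Section 6 identifies the action.

## 2 Notations and Preliminaries

We write $M_+(E)$ for the finite measures on $E$ with the weak topology, and $|\alpha|$ for total mass. Put $\Psi(s)=s\log s-s+1$ and

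$$H(\alpha|\beta)=\int\Psi\Big(\frac{d\alpha}{d\beta}\Big)d\beta,\qquad \operatorname{Ent}(\alpha|\beta)=H(\alpha|\beta)-|\beta|,$$

with value $\infty$ unless $\alpha\ll\beta$. The horizon $T<\infty$ is arbitrary and fixed. The parameter $N$ tends to infinity along any sequence. LDP means large deviation principle with speed $N$.

### 2.1 Annihilating systems

Let $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_\ell$ be a Polish space split into clopen sets, called types. A point of $\Omega$ is the free trajectory of one particle. Let $M_N,M\in M_+(\Omega)$ with $M(\Omega_i)>0$. There are $n_i$ particles of type $i$, where $n_i/N\to M(\Omega_i)$. Their free trajectories are independent, with law $M_N(\cdot\,|\,\Omega_i)$.

Given the trajectories, each pair independently receives a first contact time $\tau\in[0,T]\cup\{\infty\}$. Its law on $[0,T]$ is a subprobability kernel $q_N(\omega,\omega',dt)$, symmetric in $\omega,\omega'$. At time $\tau$ the pair annihilates if both particles are still alive. Later contacts of that pair would have no effect. Define

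$$Q_N(d\omega,d\omega',dt)=N\,M_N(d\omega)M_N(d\omega')\,q_N(\omega,\omega',dt),$$

$$K^N_tg(\omega)=N\!\int q_N(\omega,\omega',[0,t])\,g(\omega')M_N(d\omega'),\qquad \Lambda_N(\omega,I)=N\!\int q_N(\omega,\omega',I)M_N(d\omega').$$

Write $\Lambda_N(\omega)=\Lambda_N(\omega,[0,T])$.

**Assumption 2.1.**

- **(A1)** $M_N\to M$ and $Q_N\to Q$ weakly.
- **(A2)** For $M_N$-a.e. $\omega$, the measure $\Lambda_N(\omega,\cdot)$ has no atoms. There are $C,\theta>0$ such that, for every interval $I\subset[0,T]$,
$$\limsup_N\int e^{\theta\Lambda_N}dM_N<\infty,\qquad \limsup_N\int\Lambda_N(\cdot,I)^2dM_N\le C|I|^{1+\theta}.$$
- **(A3)** If $|g_N|\le1$ and $g_NM_N\to0$ weakly, then $\|K^N_tg_N\|_{L^1(M_N)}\to0$ for every $t$.

By (A2) the finite contact times are almost surely distinct, so the dynamics is well defined. By lower semicontinuity, $Q=M(d\omega)Q_\omega(d\omega',dt)$, and $\Lambda(\omega,I):=Q_\omega(\Omega\times I)$ obeys both bounds in (A2). The second bound shows that $\Lambda(\omega,\cdot)$ has no atoms for a.e. $\omega$.

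### 2.2 Records and their rate function

A *record* $c$ is either a survivor $\omega$, or an unordered pair $\{\omega,\omega'\}$ together with its annihilation time $t$. Put $\zeta(c)=T$ in the first case and $\zeta(c)=t$ in the second. Records form a Polish space $S=\Omega\sqcup S_2$. We identify measures on $S_2$ with symmetric measures on $\Omega^2\times[0,T]$ of the same mass. Set

$$L_N=\frac1N\sum_{\text{records }c}\delta_c,\qquad m_N=M_N+\tfrac12Q_N,\qquad m=M+\tfrac12Q .$$

For a function $F$ on $S$, equal to $f$ on $\Omega$ and to $\gamma$ on $S_2$, define

$$a^F(\omega,t)=f(\omega)+\int_{s\ge t}\gamma(\omega,\omega',s)\,Q_\omega(d\omega',ds).\tag{2.1}$$

Under $\nu=Fm$, the function $a=a^F$ is the density of particles that have free trajectory $\omega$ and are alive at time $t$. Write $a_0=a(\cdot,0)$ and $(a\otimes a)(\omega,\omega',t)=a(\omega,t)a(\omega',t)$. The rate function is

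$$\mathcal I(\nu)=H(a_0M\,|\,M)+\tfrac12H\big(\gamma Q\,\big|\,(a\otimes a)Q\big)\tag{2.2}$$

if $\nu=Fm$ and $\int_{\Omega_i}a_0\,dM=M(\Omega_i)$ for all $i$. Otherwise $\mathcal I(\nu)=\infty$.

**Lemma 2.2.** *Let $\nu=Fm\in M_+(S)$.*

*(i) If $H(\nu|m)<\infty$, then $a_0\in L\log L(M)$.*

*(ii) The right side of (2.2) equals $H(\nu|m)+\frac12\int a\otimes a\,dQ-\frac12|Q|$.*

*(iii) $\mathcal I$ has at most one zero.*

*Proof.* (i) By (2.1), $a_0(\omega)$ is the integral of $F$ against a measure of mass $1+\Lambda(\omega)$. The $M$-integral of these measures is at most $2m$. Jensen's inequality therefore bounds $\int a_0\log\frac{a_0}{1+\Lambda}dM$ by $2\int F\log^+F\,dm$. Now use

$$a_0\log a_0\le2a_0\log\frac{a_0}{1+\Lambda}+(1+\Lambda)^2 .$$

(ii) For a.e. $\omega$, the function $a(\omega,\cdot)$ decreases continuously from $a_0$ to $f$. Hence $\Psi(a_0)=\Psi(f)+\int\gamma\log a\,dQ_\omega$, and $\int\gamma\log^-a\,dQ_\omega\le1$. It follows that

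$$H(a_0M|M)=H(fM|M)+\int\gamma\log a\,dQ .$$

If either expression in (ii) is finite, then so is $H(a_0M|M)$, by (i). Then $\gamma\log a\in L^1(Q)$, and the claim follows by expanding the logarithm and using the symmetry of $Q$.

(iii) At a zero, $a_0=1$ and $\gamma=a\otimes a$. Let $a,b$ come from two zeros, and use a prime for evaluation at $\omega'$. Then

$$\int|a-b|(\cdot,t)\,dM=-\frac12\int_{s\le t}\Big(|a-b|(a'+b')+\operatorname{sgn}(a-b)(a+b)(a'-b')\Big)dQ .$$

By the symmetry of $Q$, the right side is at most $0$. ∎

### 2.3 Three models

**Model 1 (membrane).** This is the model of [CF1]. Let $D_\pm$ be adjacent bounded Lipschitz domains with interface $\Sigma$ and surface measure $\sigma$, satisfying the standing assumption of that paper. Let $\rho_\pm\in C^1(\overline D_\pm)$ be strictly positive. Put $E=\overline D_+\sqcup\overline D_-$ and $\pi=\rho_\pm dx$. Let $X$ be the reflected diffusion with generator $\frac1{2\rho_\pm}\nabla\cdot(\rho_\pm\nabla)$.

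For dyadic $\varepsilon$ and $N=\varepsilon^{-d}$, particles move as the lattice walks $X^N$ of [CF1], which are symmetric for a measure $\pi_N$. The interface is discretized by points $z\in\Sigma^\varepsilon$, with weights $\sigma_\varepsilon(z)$ and nearest lattice sites $z_\pm$. Each pair at $(z_+,z_-)$ annihilates at rate

$$\frac{\lambda\,\sigma_\varepsilon(z)}{N\pi_N(z_+)\pi_N(z_-)} .$$

There are $N$ particles on each side. The measure $M_N$ is the law of $X^N$ started from $\bar u\pi_N$, where $\bar u\ge0$ is continuous and $\int_{D_\pm}\bar u\,d\pi=1$. Let $\kappa$ be the measure on $E^2$ that puts $\lambda\sigma(dz)$ on each of the two ordered pairs formed by the two copies of $z\in\Sigma$. (These rates give the limiting flux $\lambda u_+u_-\sigma$. The integral equations in the arXiv version of [CF1] display $\lambda/2$ at this place.)

**Model 2 (Brownian spheres).** Let $d\ge2$, let $E=\mathbb T^d\times\{1,\dots,\ell\}$, and let $\pi$ be Lebesgue measure. Type $i$ has generator $D_i\Delta$ with $D_i>0$, and a continuous initial density $\bar u_i>0$.

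Fix $r_{ij}=r_{ji}\ge0$. Types $i$ and $j$ make contact when their distance equals $r_{ij}\varepsilon$. The scaling is $N\varepsilon^{d-2}=1$ for $d\ge3$ and $N=\log(1/\varepsilon)$ for $d=2$. If $r_{ij}=0$ there is no contact and $\kappa_{ij}=0$. Otherwise put

$$\kappa_{ij}=(D_i+D_j)(d-2)|\mathbb S^{d-1}|r_{ij}^{d-2}\quad(d\ge3),\qquad \kappa_{ij}=2\pi(D_i+D_j)\quad(d=2).$$

Let $\kappa$ put the measure $\kappa_{ij}dx$ on the pairs $((x,i),(x,j))$.

In Models 1 and 2, $\Omega=D([0,T],E)$ and $M$ is the law of $X$ started from $\bar u\pi$. The process $X$ is a symmetric Feller diffusion, with semigroup $P_t$ and continuous density $p(t,x,y)$ relative to $\pi$.

Let $M^{t,y}$ be the following measure on paths. Run one copy of $X$ from $y$ forward from time $t$, run an independent copy backward, and weight the result by $\bar u(\omega_0)$. Then $\int M^{t,y}\pi(dy)=M$. For $f\in C_b(\Omega)$, the function $U^f_t(y):=M^{t,y}(f)$ is jointly continuous, by the Feller property. Write $\kappa_1$ for the marginal of $\kappa$.

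**Model 3 (ballistic spheres).** Let $d\ge2$ and $\Omega=\mathbb T^d\times B$, where $B$ is a closed ball of velocities. Let $M_N=M=\bar\rho(x,v)\,dx\,dv$ with $\bar\rho$ bounded. Particles move along $x+tv$. They make contact when their distance equals $\varepsilon$ and is decreasing, where $N\varepsilon^{d-1}=1$. Let $c_d$ be the volume of the unit ball of $\mathbb R^{d-1}$.

### 2.4 Main results (rigorous statements)

**Theorem 2.3 (Large deviations).** *Under Assumption 2.1, $L_N$ satisfies the LDP in $M_+(S)$ with good rate function $\mathcal I$. This function has exactly one zero, and $L_N$ converges to it exponentially fast in probability.*

**Theorem 2.4 (The three models).** *Models 1, 2 and 3 satisfy Assumption 2.1. In Models 1 and 2,*

$$Q(d\omega,d\omega',dt)=dt\int\kappa(dy,dy')\,M^{t,y}(d\omega)\,M^{t,y'}(d\omega').\tag{2.3}$$

*In Model 3, $Q$ is the measure $c_d|v-v'|\,\bar\rho(x,v)\bar\rho(x',v')\,dx\,dv\,dv'dt$ on the set $x'=x+t(v-v')$.*

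In Model 3, formula (2.2) is already a kinetic action. Let $\rho_t(x,v)$ be the density of living particles and $J(t,x,v,v')$ the density of annihilations, so that $(\partial_t+v\cdot\nabla)\rho=-\int J\,dv'$. Then

$$\mathcal I=H(\rho_0|\bar\rho)+\tfrac12H\big(J\,\big|\,c_d|v-v'|\,\rho_t(x,v)\rho_t(x,v')\big).$$

In Models 1 and 2, let $u^N_t$ be $1/N$ times the counting measure of the living particles. Let $J^N$ give mass $1/N$ to both $(t,x,x')$ and $(t,x',x)$ whenever a pair at $x,x'$ annihilates at time $t$. The *trace* $u^*$ of a path of measures $u$ is defined by

$$u^*_t(y)\,\kappa_1(dy)\,dt=\lim_{h\downarrow0}\Big(\int p(h,x,y)\,u_t(dx)\Big)\kappa_1(dy)\,dt\quad\text{weakly}.\tag{2.4}$$

For continuous $\chi(x)$ and $V(t,x)$, put

$$z_t(y)=M^{t,y}\big(e^{\chi(\omega_0)+\int_0^tV(s,\omega_s)ds}\big).$$

This is the solution of the linear heat equation for $X$ with potential $V$ and initial value $\bar ue^\chi$.

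**Theorem 2.5 (Density and flux).** *In Models 1 and 2, $(u^N,J^N)$ satisfies the LDP in $D([0,T],M_+(E))\times M_+([0,T]\times E^2)$ with a good rate function $\mathcal R$. It is infinite unless $u$ is continuous, $J$ is symmetric, and $u_0$ gives type $i$ the mass $M(\Omega_i)$. For such $(u,J)$ the following hold.*

*(a) Put*

$$\mathcal S(u,J)=\sup_{\chi,V}\Big\{\langle u_0,\chi\rangle+\int_0^T\!\langle u_t,V_t\rangle dt+\operatorname{Ent}(u_T|z_T\pi)+\tfrac12\operatorname{Ent}\big(J\,|\,(z_t\otimes z_t)\kappa\,dt\big)\Big\}.$$

*If $\mathcal S=\infty$, then $\mathcal R=\infty$. Otherwise the trace exists and*

$$\mathcal R(u,J)=|M|+\mathcal S(u,J)+\frac12\int_0^T\!\!\int u^*_t(y)u^*_t(y')\,\kappa(dy,dy')\,dt .$$

*(b) In Model 2, $\mathcal R$ equals the action $\mathcal A$ of (1.1). Here $\mathcal A=\infty$ unless $u_t$ has a density for a.e. $t$ and $J$ has a density $(J_{ij}(t,x))$ on the spatial diagonal.*

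## 3 A Dilute Repulsive Gas

In this section $S$ is any Polish space, $m_N,m\in M_+(S)$, and $\varphi_N:S^2\to[0,1]$ is symmetric and measurable. Norms are those of $L^p(m_N)$. Put

$$\Phi_Ng(x)=N\!\int\varphi_N(x,y)g(y)\,m_N(dy),\qquad e_N=\Phi_N1,\qquad \Gamma_N=N\varphi_N\,m_N\otimes m_N .$$

We assume:

- **(G1)** $m_N\to m$ and $\Gamma_N\to\Gamma$ weakly.
- **(G2)** $\limsup_N\|e_N\|_4<\infty$.
- **(G3)** If $|g_N|\le1$ and $g_Nm_N\to0$ weakly, then $\|\Phi_Ng_N\|_1\to0$.

By (G2), the marginals of $\Gamma$ have a density in $L^2(m)$. Put $\mathcal E_N(g)=\int g\otimes g\,d\Gamma_N$ and $\mathcal E(g)=\int g\otimes g\,d\Gamma$. For $0\le g,g'\le R$,

$$|\mathcal E_N(g)-\mathcal E_N(g')|\le2R\int|g-g'|e_N\,dm_N\le CR^{3/2}\|g-g'\|_1^{1/2},\tag{3.1}$$

and likewise for $\mathcal E$ and $m$.

Let $\Pi_N$ be a Poisson process of intensity $Nm_N$. For a configuration of points, let $Z$ be the product of $1-\varphi_N$ over all unordered pairs. Define $\mathcal F(\nu)=H(\nu|m)+\frac12\mathcal E(f)$ if $\nu=fm$, and $\mathcal F(\nu)=\infty$ otherwise.

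**Theorem 3.1.** *(a) For every $\nu\in M_+(S)$,*

$$\inf_{O}\limsup_N\frac1N\log\mathbb E\big[Z(\Pi_N);\ \Pi_N/N\in O\big]\le-\mathcal F(\nu),$$

*where $O$ runs over the neighbourhoods of $\nu$.*

*(b) Let $\nu=fm$ with $f$ bounded, and split $S$ into finitely many clopen classes $S^i$. Let $k_i=k_i(N)$ be integers with $k_i/N\to\nu(S^i)$, and $k_i=0$ if $\nu(S^i)=0$. Then for every neighbourhood $O$ of $\nu$,*

$$\liminf_N\frac1N\log\mathbb E\big[Z(\Pi_N);\ \Pi_N/N\in O,\ \Pi_N(S^i)=k_i\ \forall i\big]\ge-\mathcal F(\nu).$$

### 3.1 Reduction to finitely many cells

Choose increasing finite partitions $\mathcal P_r$ of $S$ into $m$-continuity sets, refining the classes. We require that the cells of diameter greater than $1/r$ have total $m$-mass tending to $0$. For $f\in L^1(m)$, the cell averages $f_r$ then converge to $f$ in $L^1(m)$. Set

$$\delta_r=\limsup_N\ \sup\Big\{\|\Phi_Ng\|_1:\ |g|\le1,\ \int_Ag\,dm_N=0\ \ \forall A\in\mathcal P_r\Big\}.$$

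**Lemma 3.2.** *We have $\delta_r\to0$. Given $\eta>0$, for each large $r$ there is $C_r$ such that, for large $N$ and all $g$,*

$$\|\Phi_Ng\|_1\le\eta\|g\|_2+C_r\sum_{A\in\mathcal P_r}\Big|\int_Ag\,dm_N\Big| .\tag{3.2}$$

*The convergence of $\Gamma_N$ is not needed here.*

*Proof.* Let $N_r\uparrow\infty$, and let $g_r$ be admissible for $\mathcal P_r$ and $m_{N_r}$. For $\psi\in C_b(S)$ and fixed $s$,

$$\limsup_r\Big|\int\psi g_r\,dm_{N_r}\Big|\le\|\psi-\psi_s\|_{L^1(m)} .$$

So $g_rm_{N_r}\to0$ weakly, and (G3) gives $\delta_r\to0$.

For (3.2), take $\|g\|_2=1$ and let $P$ denote averaging over cells with respect to $m_N$. Write $g=g'+g''$ with $g'=g\mathbf 1_{\{|g|\le R\}}$. Then

$$\|\Phi_N(g'-Pg')\|_1\le2R(\delta_r+o(1)),\qquad \|\Phi_N(g''-Pg'')\|_1\le2\|e_N\|_4\|g''\|_{4/3}\le CR^{-1/2}.$$

Finally, $\|\Phi_NPg\|_1\le\int|Pg|e_N\,dm_N$. In this integral, cells with $m(A)>0$ contribute at most the last term of (3.2). The others contribute $o(1)$, by Hölder's inequality. Choose $R$ and then $r$. ∎

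Fix $D\ge1$ and $r$. The *good cells* are the sets $A\cap\{e_N\le D\}$, where $A\in\mathcal P_r$, $m(A)>0$ and $m_N(A\cap\{e_N\le D\})\ge m(A)/2$. Let $G$ be their union. Put $\mu=m_N|_G$, and $\mu_A=\mu(A)$ for a good cell $A$. By Markov's inequality, with $C$ independent of $r$,

$$m_N(G^c)\le2m_N(e_N>D)+o(1)\le C/D+o(1).\tag{3.3}$$

Let $w$ be the $\mu\otimes\mu$-average of $N\varphi_N$ over products of good cells. It is bounded uniformly in $N$, and $\int w(x,y)\mu(dy)\le D$. On $G$, with $P$ now averaging over good cells, we have $\Phi_N-P\Phi_NP=\Phi_N(1-P)+(1-P)\Phi_NP$. By symmetry of $\Phi_N$,

$$\sup_{|g|\le1}\int\Big|\int(w-N\varphi_N)(x,y)g(x)\,\mu(dx)\Big|\,\mu(dy)\le4\delta_r+o(1).\tag{3.4}$$

### 3.2 The superexponential estimate

Let $\mathbf n=(n_A)$ be a vector of counts in the good cells. Let $g_{\mathbf n}$ equal $n_A/(N\mu_A)$ on $A$ and $0$ off $G$, and put

$$U_{\mathbf n}(x)=\int w(x,y)g_{\mathbf n}(y)\,\mu(dy).$$

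Under $\mathbb P_{\mathbf n}$, place $n_A$ independent points with law $\mu(\cdot\,|\,A)$ in each $A$. Write $Z(\mathbf n)=\mathbb E_{\mathbf n}Z$.

Fix $R\ge1$ and $\eta\in(0,1)$, and put $L=R(|m|+1)(RD+1)$. Call the step from $\mathbf n$ to $\mathbf n+\mathbf 1_A$ *regular* if

$$\Big|\log\frac{Z(\mathbf n+\mathbf 1_A)}{Z(\mathbf n)}+U_{\mathbf n}(A)\Big|\le\eta .$$

**Lemma 3.3.** *Let $r$ be large in terms of $R,D,\eta$, and then let $N$ be large. If $g_{\mathbf n}\le R$ and $Z(\mathbf n)\ge e^{-LN}$, then the cells giving an irregular step from $\mathbf n$ have total $\mu$-mass at most $\eta$.*

*Proof.* We may assume $n=\sum n_A\ge1$. Note that $n\le RN|\mu|$. Let $x_1,\dots,x_n$ be i.i.d. with law $\mu/|\mu|$, and let $\mathcal C$ be the event that their counts equal $\mathbf n$. Conditioning on $\mathcal C$ gives $\mathbb P_{\mathbf n}$. Stirling's formula and $g_{\mathbf n}\le R$ give

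$$\mathbb P(\mathcal C)\ge e^{-RN|\mu|-o(N)} .$$

Let $\psi=\pm1$ be constant on cells. Define

$$V_k(x)=\prod_{i\le k}\big(1-\varphi_N(x,x_i)\big),\qquad U_k(x)=\frac1N\sum_{i\le k}w(x,x_i),$$

$$h_k=\psi\,V_k\,e^{-(U_{\mathbf n}-U_k)^+},\qquad Y_k=\int h_k\,d\mu .$$

Then $|h_k|\le1$, and $h_k$ depends only on $x_1,\dots,x_k$. On $\mathcal C$ we have $U_k\le U_{\mathbf n}=U_n$, and hence

$$Y_n-Y_0=\int\psi\,(V_n-e^{-U_{\mathbf n}})\,d\mu,\qquad h_k=h_{k-1}\big(1-\varphi_N(\cdot,x_k)\big)e^{w(\cdot,x_k)/N}.$$

Therefore $|Y_k-Y_{k-1}|\le\xi_k/N+O(N^{-2})$ on $\mathcal C$, where

$$\xi_k=\Big|\int(w-N\varphi_N)(x,x_k)\,h_{k-1}(x)\,\mu(dx)\Big|\le2D .$$

By (3.4), the conditional mean of $\xi_k$ given the earlier points is at most $(4\delta_r+o(1))/|\mu|$. For $\vartheta>0$ we have $e^{\vartheta\xi_k}\le1+\xi_ke^{2\vartheta D}$. So for $\eta'>0$,

$$\mathbb P_{\mathbf n}(|Y_n-Y_0|>\eta')\le\exp\Big(N\big[R|\mu|-\tfrac12\vartheta\eta'+4R\delta_re^{2\vartheta D}+o(1)\big]\Big).$$

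Choose $\vartheta$ large and then $r$ large. The right side is then at most $e^{-(L+1)N}$, uniformly in $\mathbf n$ and $\psi$.

Now $\mu_AZ(\mathbf n+\mathbf 1_A)=\mathbb E_{\mathbf n}[Z\int_AV_n\,d\mu]$. Take for $\psi$ the deterministic signs of the differences below. Since $Z\le1$,

$$\sum_A\mu_A\Big|\frac{Z(\mathbf n+\mathbf 1_A)}{Z(\mathbf n)}-e^{-U_{\mathbf n}(A)}\Big|=\frac{\mathbb E_{\mathbf n}[Z\,(Y_n-Y_0)]}{Z(\mathbf n)}\le\eta'+2|\mu|e^{-N}.$$

As $e^{-U_{\mathbf n}}\ge e^{-RD}$, Markov's inequality gives the lemma for small $\eta'$. ∎

Call $\mathbf n$ *reachable* if $g_{\mathbf n}\le R$ and $\mathbf n$ is obtained from $0$ by regular steps. Each such step costs a factor of at most $e^{RD+1}$. Thus $Z(\mathbf n)\ge e^{-LN}$, and Lemma 3.3 applies at every reachable vector. Summing over the steps gives

$$\Big|\frac1N\log Z(\mathbf n)+\frac12\mathcal E_N(g_{\mathbf n})\Big|\le\eta R|\mu|+o(1).\tag{3.5}$$

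### 3.3 Proof of Theorem 3.1

(a) If $H(\nu|m)=\infty$, use $Z\le1$, Chebyshev's inequality and the identity $\mathbb Ee^{\langle\Pi_N,\psi\rangle}=\exp(N\int(e^\psi-1)dm_N)$. So let $\nu=fm$ with $H(\nu|m)<\infty$.

Fix $R\ge1$ and $\beta\in(0,1)$, and take $\eta=\beta$. By (3.3), we can choose $D$ so that, for large $N$,

$$m_N(G^c)\le\beta,\qquad \mathbb P(\Pi_N(G^c)>\beta N)\le e^{-N/\beta}.$$

Take $r$ large. By Cramér's bound, for small enough $\beta'\le\beta$ the event

$$\mathcal B=\Big\{\sum_{A\in\mathcal P_r}|\Pi_N(A)/N-\nu(A)|\le\beta'\Big\}$$

has probability at most $\exp(-N[H(f_rm|m)-\beta])$. This event contains $\{\Pi_N/N\in O\}$ for some neighbourhood $O$ of $\nu$.

Condition on the points outside $G$ and on the good counts $\mathbf n$. Suppose that $\mathcal B$ holds and $\Pi_N(G^c)\le\beta N$. Starting from $0$, make regular steps subject to

$$n'_A\le\min\big(n_A,\ \lfloor N\mu_A(f_r\wedge R)(A)\rfloor\big),$$

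until none is possible. By Lemma 3.3, the cells still below this bound have mass at most $\eta$. Hence

$$\|g_{\mathbf n'}-f_r\wedge R\|_1\le(2R+2)\beta+o(1).$$

Deleting points can only increase $Z$. By (3.5) and (3.1), the conditional mean of $Z$ is therefore at most

$$Z(\mathbf n')\le\exp\big(-N[\tfrac12\mathcal E(f_r\wedge R)-C_R\beta^{1/2}-o(1)]\big).$$

So the left side in (a) is at most

$$\max\big\{-1/\beta,\ -H(f_rm|m)-\tfrac12\mathcal E(f_r\wedge R)+\beta+C_R\beta^{1/2}\big\}.$$

Let $r\to\infty$, then $\beta\to0$, then $R\to\infty$.

(b) Assume $\nu\ne0$, the other case being trivial. Put $R=1+2\|f\|_\infty$ and fix $\beta\in(0,1)$. Give each good cell the capacity $\lfloor(1+\beta)N\mu_Af_r(A)\rfloor$. For $D$ large, the capacity of each class with $\nu(S^i)>0$ exceeds $k_i$ by at least $\beta\nu(S^i)N/2$. Choose $\eta\le\beta$ so that $R\eta N$ is smaller than each of these margins, and take $r$ large.

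As long as class $i$ holds fewer than $k_i$ points, its cells below capacity have mass greater than $\eta$. By Lemma 3.3, one of them gives a regular step. We thus obtain a reachable $\mathbf n$ with exactly $k_i$ points in each class and with $g_{\mathbf n}\le(1+\beta)f_r$. Comparing total masses gives

$$\|g_{\mathbf n}-f_r\|_1\le2\beta|\nu|+o(1).$$

For $\beta$ small and $r$ large, every configuration in $G$ with these counts has its empirical measure in $O$. The probability that $\Pi_N$ is such a configuration is $\exp(-N\int\Psi(g_{\mathbf n})\,dm_N+o(N))$. Multiply this by $Z(\mathbf n)$, and use (3.5), (3.1) and the uniform continuity of $\Psi$ on $[0,R]$. Letting $r\to\infty$ and then $\beta\to0$ proves (b). ∎

## 4 Large Deviations for the Records

We return to Assumption 2.1. In this section, norms of functions on $\Omega$ are taken in $L^p(M_N)$. By (A2), all moments of $\Lambda_N$ are bounded. Since both marginals of $Q_N$ equal $\Lambda_NM_N$, Hölder's inequality gives

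$$\|K^N_tg\|_p\le C_p\|g\|_{4p}.\tag{4.1}$$

Lemma 3.2 applies to $K_t^N$, by (A2) and (A3).

### 4.1 Gibbs representation

For two records $c,c'$, put

$$\varphi_N(c,c')=1-\prod_{\omega\in c,\ \omega'\in c'}\Big(1-q_N\big(\omega,\omega',[0,\zeta(c)\wedge\zeta(c')]\big)\Big).$$

**Lemma 4.1.** *Suppose the free trajectories form a Poisson process of intensity $NM_N$. Then the configuration of records has density $e^{N|Q_N|/2}Z$ with respect to the law of $\Pi_N$.*

*Proof.* Consider a splitting of the particles into survivors and pairs, where each pair dies at its contact time. By induction on these times, it is the actual outcome if and only if no two particles from different records make contact before the earlier of the two records ends. By independence of the contact times, this condition contributes the factor $Z$.

There are $n!/(l!\,k!\,2^k)$ splittings of $n$ particles into $l$ survivors and $k$ pairs. The law of the records on this sector is therefore

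$$e^{-N|M_N|}\,Z\,\frac{(NM_N)^{\otimes l}}{l!}\,\frac{(NQ_N/2)^{\otimes k}}{k!}.$$

The law of $\Pi_N$ has the same form, without $Z$ and with normalizing factor $e^{-N|m_N|}$. ∎

### 4.2 Short cycles

Let $\tilde\varphi_N(c,c')\ge\varphi_N(c,c')$ be the sum of the terms $q_N$ that appear in the definition of $\varphi_N(c,c')$.

**Lemma 4.2.** $N\iint(\tilde\varphi_N-\varphi_N)\,dm_N\,dm_N\to0$.

*Proof.* Abbreviate $q_{ij}=q_N(\omega_i,\omega_j,[0,T])$. In the following integrals, every variable is integrated against $M_N$. By Bonferroni's inequality, the quantity in the lemma is at most $C(\triangle+\square)$, where

$$\triangle=N^2\!\int q_{12}q_{13}q_{23}\,(1+\Lambda_N(\omega_3)),\qquad \square=N^3\!\int q_{12}q_{24}q_{43}q_{31}.$$

Let $b(\omega_2,\omega_3)=N\int q_{12}q_{13}M_N(d\omega_1)$. Then $\square=N\iint b^2$. By Cauchy–Schwarz,

$$\triangle^2\le\square\int\Lambda_N(1+\Lambda_N)^2dM_N .$$

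It remains to show that $\square\to0$. Take a Poisson process $(\omega_i)$ of intensity $NM_N$ and independent fair signs $s_i$. Put

$$g(\omega)=\sum_is_i\,q_N(\omega,\omega_i,[0,T]).$$

The covariance of $g$ is $b$, so $\square=\mathbb E\|K_T^Ng\|_2^2$. We have $\mathbb E\,g(\omega)^{2p}\le C_p(1+\Lambda_N(\omega))^p$. For every Borel set $A$,

$$\mathbb E\Big(\int_Ag\,dM_N\Big)^2\le\|\Lambda_N\|_2^2/N\to0 .$$

Thus $\mathbb E\|K^N_Tg\|_1\to0$ by (3.2). By (4.1), $\mathbb E\|K_T^Ng\|_4^4$ is bounded. Interpolation finishes the proof. ∎

### 4.3 The limiting interaction

**Lemma 4.3.** *The pair $(m_N,\varphi_N)$ satisfies (G1)–(G3), with $\mathcal E(F)=\int a^F\otimes a^F\,dQ$.*

*Proof.* Define $a_N^F$ by (2.1) with $Q_N$ and $M_N$ in place of $Q$ and $M$. For $|F|\le1$,

$$|a_N^F|\le1+\Lambda_N,\qquad |a_N^F(\cdot,t)-a_N^F(\cdot,s)|\le\Lambda_N(\cdot,[s,t]).$$

Also $e_N(c)\le\sum_{\omega\in c}K_T^N(1+\Lambda_N)(\omega)$, so (4.1) gives (G2). By Lemma 4.2, it suffices to check (G1) and (G3) for $\tilde\varphi_N$. For $|F|,|F'|\le1$,

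$$N\!\iint\tilde\varphi_N\,F\otimes F'\,dm_Ndm_N=\int a_N^F(\omega,t)\,a_N^{F'}(\omega',t)\,dQ_N .\tag{4.2}$$

Split $[0,T]$ into intervals $I_k=[t_k,t_{k+1}]$ of length $h$. By (A2), $\|\max_k\Lambda_N(\cdot,I_k)\|_2\le Ch^{\theta/2}$ for large $N$. So, uniformly in $F$ and $F'$, the integral (4.2) is within $Ch^{\theta/2}$ of

$$\sum_k\int a_N^F(\cdot,t_k)\,\big(K^N_{t_{k+1}}-K^N_{t_k}\big)a_N^{F'}(\cdot,t_k)\,dM_N .\tag{4.3}$$

The same time discretization is valid for $Q$.

Suppose that $F_N'm_N\to0$ weakly. The pairs with $\zeta=t_k$ form an $m$-null set, so $a_N^{F_N'}(\cdot,t_k)M_N\to0$ weakly. By (3.2), (4.1) and interpolation, $K_t^Na_N^{F_N'}(\cdot,t_k)\to0$ in $L^2$. Hence (4.3) tends to $0$ uniformly in $F$. This proves (G3).

Now let $F,F'$ be continuous. Then $a_N^F(\cdot,t_k)M_N\to a^F(\cdot,t_k)M$ weakly. Take partitions of $\Omega$ as in Section 3.1. By (3.2) and (4.1), we may replace both factors in (4.3) by the cell averages of their limits. The error vanishes as $N\to\infty$ and then $r\to\infty$. For these step functions, (A1) gives convergence. Letting $r\to\infty$ and $h\to0$ shows that (4.2) converges to $\int a^F\otimes a^{F'}dQ$.

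By (2.1), this limit is $\int F\otimes F'\,d\Gamma$ for a finite positive measure $\Gamma$ on $S^2$. The measures $\Gamma_N$ are tight by (G2), and products of continuous functions determine the limit. So (G1) holds. ∎

### 4.4 Proof of Theorem 2.3

Our system is the Poisson system conditioned on the numbers $n_i$. The conditioning event has probability $e^{-o(N)}$. By Lemma 4.1,

$$\mathbb P(L_N\in O)=e^{N|Q|/2+o(N)}\,\mathbb E\big[Z(\Pi_N);\ \Pi_N/N\in O,\ \Pi_N\text{ has }n_i\text{ particles of type }i\ \forall i\big].$$

Since $(m_N)$ is tight with bounded mass, $\Pi_N/N$ is exponentially tight. As $Z\le1$, so is $L_N$.

*Upper bound.* If $\nu$ has the wrong type masses, then $L_N$ eventually avoids a neighbourhood of $\nu$. Otherwise, Theorem 3.1(a) and Lemmas 4.3 and 2.2(ii) give the local upper bound $-\mathcal I(\nu)$.

*Lower bound.* Let $\nu=Fm$ with $\mathcal I(\nu)<\infty$. Put

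$$F_R=(1-1/R)(F\wedge R)+\sum_ic_i\mathbf 1_{\Omega_i},$$

where the constants $c_i>0$ restore the type masses. Then $c=\max c_i\to0$ as $R\to\infty$. Moreover $F_Rm\to\nu$ and $H(F_Rm|m)\to H(\nu|m)$. Since $a^{F_R}\le a+c$,

$$\mathcal E(F_R)\le\mathcal E(F)+2c\int a_0\Lambda\,dM+c^2|Q| .$$

The integral is finite, because $a_0\in L\log L$ and $\Lambda$ has an exponential moment. Thus $\limsup_R\mathcal I(F_Rm)\le\mathcal I(\nu)$.

We may therefore assume that $F$ is bounded and that survivors of every type have positive mass. Apply Theorem 3.1(b), with one class for each type of survivor and one for each unordered pair of types. In a class $S'$ of pairs, prescribe $\lfloor N\nu(S')\rfloor$ points. Choose the numbers of survivors so that type $i$ has exactly $n_i$ particles. This gives the local lower bound $-\mathcal I(\nu)$.

The matching local bounds imply that $\mathcal I$ is lower semicontinuous. With exponential tightness they give the LDP with a good rate function [DZ, Theorem 4.1.11 and Lemma 1.2.18]. Such a function has a zero, which is unique by Lemma 2.2(iii). The upper bound then gives exponential convergence to it. ∎

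**Remark 4.4.** If $\nu$ contains no pairs, the lower bound uses only configurations without pairs. Hence

$$\lim_N\frac1N\log\mathbb P(\text{no annihilation by time }T)=-\inf\Big\{H(fM|M)+\tfrac12\int f\otimes f\,dQ\Big\},$$

where $f$ has the prescribed type masses. For Brownian spheres, Theorem 2.5 identifies this limit as $-\inf_u\mathcal A(u,0)$.

## 5 Verification for the Three Models

### 5.1 Compactness for Markov particles

Consider Models 1 and 2. In Model 2, put $X^N=X$ and $\pi_N=\pi$. Let $p^N$ be the transition density of $X^N$ relative to $\pi_N$. We shall check (A2) and the following two properties.

- **(B1)** $\pi_N\to\pi$ and $M_N\to M$ weakly. For each $t>0$, $p^N(t,\cdot,\cdot)-p(t,\cdot,\cdot)\to0$ uniformly on the state space of $X^N$.
- **(B2)** For $0<h\le T$ and $\psi\in C(E^2)$,
$$N\!\iint\psi(x,x')\,\mathbb P_{x,x'}(\tau\le h)\,\pi_N(dx)\pi_N(dx')\to\int_0^h\!ds\int(P_s\otimes P_s)\psi\,d\kappa .$$

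**Lemma 5.1.** *Conditions (A2), (B1) and (B2) imply (A1) and (A3), with $Q$ given by (2.3).*

*Proof.* Fix $t\le T$ and functions $|f|,|g|\le1$ on $\Omega$. Put $h=t/n$, $t_k=kh$ and $I_k=(t_k,t_{k+1}]$. Let $f_s,g_s$ be the martingales of conditional expectations under $M_N$. Let $\mathbb E$ denote integration over two free particles, with $M_N\otimes M_N$, and over their contact times. We estimate

$$Q_N(f\otimes g\otimes\mathbf 1_{[0,t]})=N\sum_k\mathbb E\big[f(\omega)g(\omega');\ \tau\in I_k\big].$$

The term $k=0$ is at most $Ch^{1/2}$. In the $k$th term, $f$ and $g$ may be replaced by $f_{t_{k+1}}$ and $g_{t_{k+1}}$ with no error. Replacing $f_{t_{k+1}}$ by $f_{t_{k-1}}$ costs at most

$$\Big(\sum_k\|f_{t_{k+1}}-f_{t_{k-1}}\|_2^2\Big)^{1/2}\Big(\sum_k\|\Lambda_N(\cdot,I_k)\|_2^2\Big)^{1/2}\le Ch^{\theta/2},$$

by orthogonality of martingale increments and (A2). The same holds for $g$.

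Let $\tau_s$ be the first contact after time $s$, ignoring earlier contacts. Then $\{\tau\in I_k\}\subset\{\tau_{t_k}\in I_k\}$. By (B1), (B2) and the Markov property, the quantities $N\sum_k\mathbb P(\tau_{t_k}\in I_k)$ and $N\mathbb P(\tau\le t)$ have the same limit, namely $\int_0^t\int P_s\bar u\otimes P_s\bar u\,d\kappa\,ds$. So replacing $\tau$ by $\tau_{t_k}$ costs $o(1)$.

Finally, condition on the past at time $t_{k-1}$, when the two positions are $x,x'$. By (B1) and (B2), $N$ times the conditional probability of $\{\tau_{t_k}\in I_k\}$ converges uniformly to the continuous function

$$w_h(x,x')=\int_h^{2h}ds\int p(s,x,y)\,p(s,x',y')\,\kappa(dy,dy').$$

We may assume $\theta\le1$. Uniformly in $f$ and $g$, we have shown that

$$\Big|Q_N(f\otimes g\otimes\mathbf 1_{[0,t]})-\sum_{k=1}^{n-1}\iint f(\omega)g(\omega')\,w_h(\omega_{t_{k-1}},\omega'_{t_{k-1}})\,dM_NdM_N\Big|\le Ch^{\theta/2}+o(1).\tag{5.1}$$

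The function $w_h$ is a uniform limit of finite sums of products of continuous functions, and $\omega\mapsto\omega_s$ is $M$-a.e. continuous. So if $g_NM_N\to0$ weakly, the sum in (5.1) tends to $0$ uniformly in $f$. This proves (A3).

For continuous $f$ and $g$, the sum in (5.1) converges to

$$\sum_k\int_h^{2h}ds\int P_sU^f_{t_{k-1}}\otimes P_sU^g_{t_{k-1}}\,d\kappa .$$

As $h\to0$, this tends to $\int_0^t\int U_s^f\otimes U_s^g\,d\kappa\,ds$. The measures $Q_N$ are tight by (A2). This gives (A1) and (2.3). ∎

### 5.2 The membrane

We use four results of [CF1].

1. The walk $X^N$ started from $\pi_N$ converges weakly to $X$ started from $\pi$.
2. The local central limit theorem holds: $p^N-p\to0$ uniformly for each $t>0$.
3. On bounded time intervals, $p^N(t,x,y)\le C(\varepsilon\vee\sqrt t)^{-d}\exp(-c|x-y|/(\varepsilon\vee\sqrt t))$.
4. We have $\sum_z\sigma_\varepsilon(z)\delta_z\to\sigma$ weakly, $\sigma_\varepsilon\le C\varepsilon^{d-1}$ and $|z_\pm-z|\le C\varepsilon$. A ball of radius $s$ contains at most $C(1\vee s/\varepsilon)^{d-1}$ points of $\Sigma^\varepsilon$.

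The first two give (B1). Let $r_N(x,x')$ be the annihilation rate of a pair, and put $\kappa_N=Nr_N\,\pi_N\otimes\pi_N$, with marginal $\kappa_{N,1}$. The last two results give $\kappa_N\to\kappa$ and

$$\sup_x\int p^N(t,x,y)\,\kappa_{N,1}(dy)\le Ct^{-1/2}.\tag{5.2}$$

Let $b_N=d\kappa_{N,1}/d\pi_N$. Then $\Lambda_N(\omega,I)\le\|\bar u\|_\infty\int_Ib_N(\omega_t)\,dt$. By (5.2) and the Markov property, the second moment of this integral is at most $C|I|^{3/2}$. Khas'minskii's lemma bounds its exponential moments. This proves (A2).

Put $A=\int_0^hr_N(X_s,X_s')\,ds$, so that $\mathbb P_{x,x'}(\tau\le h)=\mathbb E_{x,x'}(1-e^{-A})$. By (5.2) and the heat kernel bound,

$$\alpha_N:=\sup_{x,x'}\mathbb E_{x,x'}A\le C\int_0^hs^{-1/2}\min\big(1,N^{-1}s^{-d/2}\big)ds\to0 .$$

The Markov property gives $\mathbb EA^2\le2\alpha_N\mathbb EA$. Hence $(1-\alpha_N)\mathbb EA\le\mathbb P(\tau\le h)\le\mathbb EA$. By symmetry of the walks,

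$$N\!\iint\psi\,\mathbb E_{x,x'}A\,d\pi_Nd\pi_N=\int_0^hds\int(P_s^N\otimes P_s^N)\psi\,d\kappa_N .$$

Now (B1) and bounded convergence give (B2).

### 5.3 Brownian spheres

Condition (B1) is immediate. Fix types with $r_{ij}>0$. Their relative displacement $\xi_s$ is a Brownian motion in $\mathbb R^d$ with generator $(D_i+D_j)\Delta$. Let $W(I)$ be its Wiener sausage of radius $r_{ij}\varepsilon$ over the interval $I$. We use the classical limit [Sp, LG]

$$N|W(I)|\to\kappa_{ij}|I|\quad\text{in }L^1.\tag{5.3}$$

Apply (5.3) to $[0,h]$ and to the pieces of a fixed subdivision. The overlaps between the pieces then have expected volume $o(1/N)$. Refining the subdivision shows, for bounded uniformly continuous $\psi$, that

$$N\int_{W([0,h])}\psi\to\kappa_{ij}\int_0^h\psi(\xi_s)\,ds\quad\text{in }L^1 .$$

Projecting to the torus also loses expected volume $o(1/N)$. Indeed, by the strong Markov property, $\sum_{n\in\mathbb Z^d\setminus0}\mathbb E|W\cap(W+n)|$ is at most $2\mathbb E|W|$ times

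$$\sup_{|x|\le r_{ij}\varepsilon}\ \sum_{n\ne0}\mathbb P_x\big(\xi\text{ hits }B(n,r_{ij}\varepsilon)\text{ by time }h\big).$$

This tends to $0$, since points are polar and the tails are Gaussian.

Initially overlapping pairs have measure $O(\varepsilon^d)=o(1/N)$. Apart from these, $\tau\le h$ means that $x'-x$ lies in the projected sausage. This proves (B2).

For (A2), the free densities are bounded. So $\Lambda_N(\omega,I)$ is at most a constant times the sum, over types $j$, of the conditional mean of $N|W(I)|$ given $\omega$. By Jensen's inequality it suffices to bound the moments of $N|W(I)|$.

For large $N$, (5.3) gives $\mathbb P(N|W(I)|\ge C|I|)\le1/2$, while a single ball has volume $o(1/N)$. Restart the sausage each time that $N$ times its volume reaches $C|I|$. Subadditivity and the strong Markov property give

$$\mathbb P(N|W(I)|>kC|I|)\le2^{-k}.$$

Both bounds in (A2) follow. There are no atoms, because the position at each fixed time has a density.

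### 5.4 Ballistic spheres

Put $w=v-v'$. Incoming contacts are parametrized by $x'=x+sw+\varepsilon n$ with $n\in\mathbb S^{d-1}$. The Jacobian is $\varepsilon^{d-1}(w\cdot n)_+\,dn\,ds$. So $\Lambda_N(\omega,I)\le C|I|$, which gives (A2).

Counting all incoming contacts, rather than only the first, replaces $K_t^Ng$ by $\tilde K^N_t(\bar\rho g)$, where

$$\tilde K_t^Ng(x,v)=\int_0^t\!ds\int_B\!dv'\!\int(w\cdot n)_+\,g(x+sw+\varepsilon n,v')\,dn .$$

A second contact requires $sw$ to be within $2\varepsilon$ of $\mathbb Z^d\setminus\{0\}$ for some $s\le T$. Such $w$ have measure $O(\varepsilon^{d-1})$. The replacement therefore changes $K_t^N$ by $o(1)$ as an operator on $L^\infty$, and changes $Q_N$ by $o(1)$ in total variation. Since $\int(w\cdot n)_+dn=c_d|w|$ and translations are continuous in $L^1$, we obtain (A1) with the stated $Q$.

Condition (A3) is a velocity averaging estimate of the kind introduced in [GLPS]. On the Fourier mode $k\in\mathbb Z^d$, the operator $\tilde K^N_t$ has the kernel

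$$\int_0^te^{2\pi i\,sk\cdot w}ds\int(w\cdot n)_+e^{2\pi i\,\varepsilon k\cdot n}dn$$

in $(v,v')$. Its modulus is at most $C\min(1,|k\cdot w|^{-1})$. Its Hilbert–Schmidt norm is thus $O(|k|^{-1/2})$, uniformly in $N$. For fixed $k$, the kernel converges uniformly.

Hence $\tilde K_t^N$ converges in operator norm on $L^2(dx\,dv)$ to a compact operator. In (A3), $\bar\rho g_N\to0$ weakly in $L^2$, and the conclusion follows. This completes the proof of Theorem 2.4. ∎

## 6 The Action for the Density and the Flux

The pair $(u^N,J^N)$ is the image of $L_N$ under a linear map $\nu\mapsto(u,J)$. This map is continuous at every $\nu\ll m$, because $\nu$-a.e. trajectory is continuous and the annihilation times have no atoms. The contraction principle [DZ, Theorem 4.2.1 and the remarks after it] gives the LDP, with

$$\mathcal R(u,J)=\inf\{\mathcal I(\nu):\nu\mapsto(u,J)\}.$$

From now on, $(u,J)$ satisfies the three necessary conditions in Theorem 2.5.

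### 6.1 The trace

**Lemma 6.1.** *If $H(\nu|m)<\infty$ and $\nu\mapsto(u,J)$, then the limit (2.4) exists and $u^*_t(y)=M^{t,y}(a(\cdot,t))$. Consequently*

$$\int a\otimes a\,dQ=\int_0^T\!\!\int u_t^*\otimes u^*_t\,d\kappa\,dt .$$

*Proof.* In both models, $\sup_x\int p(t,x,y)\kappa_1(dy)\le Ct^{-1/2}$ for $t\le T+1$. For the membrane this is the limit of (5.2). For continuous $\psi\ge0$ and $h\le1$, define

$$A^h(\omega,dt)=dt\int p(h,\omega_t,y)\,\psi(t,y)\,\kappa_1(dy).$$

Testing the measure on the right of (2.4) against $\psi$ gives $\int M(d\omega)\int a(\omega,t)A^h(\omega,dt)$.

As in Section 5.2, $A^h(\cdot,[0,T])$ has all exponential moments, and $\int A^h(\cdot,I)^2dM\le C|I|^{3/2}$. These bounds are uniform in $h$. For $f\in C_b(\Omega)$ and an interval $I$,

$$\int f\,A^h(\cdot,I)\,dM=\int_I\!\int\psi\,P_hU^f_t\,d\kappa_1dt\ \longrightarrow\ \int_I\!\int\psi\,U_t^f\,d\kappa_1dt .$$

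So the limiting measures on $\Omega$ have densities with respect to $M$ that obey the same bounds. By Young's inequality and density of $C_b$, the convergence extends to $f\in L\log L$. By Lemma 2.2(i), this includes each $a(\cdot,t_k)$.

Since $a$ is monotone in time, freezing it on the intervals $I_k$ of a partition costs at most $\int a_0\max_kA^h(\cdot,I_k)\,dM$. The moment bounds show that this tends to $0$ with the mesh, uniformly in $h$ and also in the limit. The final assertion follows from (2.3). ∎

In Model 2, $u^*$ is simply the density of $u$.

### 6.2 Proof of Theorem 2.5(a)

By Lemmas 2.2(ii) and 6.1, the energy term depends on $\nu$ only through $u$. It remains to compute

$$\mathcal R_0(u,J)=\inf\{H(\nu|m):\nu\mapsto(u,J)\}.$$

Consider the linear functionals

$$\langle u_0,\chi\rangle+\int_0^T\langle u_t,V_t\rangle\,dt+\langle u_T,\phi\rangle+\tfrac12\langle J,g\rangle,$$

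with continuous test functions and symmetric $g$. They separate continuous paths $u$ and symmetric $J$. In the topology they generate, $\mathcal R_0$ is convex and has compact level sets. By the Fenchel–Moreau theorem, it equals its double Legendre transform.

Each such functional equals $\int F\,d\nu$ for a bounded function $F$ of the record. Its Legendre transform is therefore $\int(e^F-1)\,dm$. By (2.3), this is

$$\int e^\phi z_T\,d\pi+\frac12\int_0^T\!\!\int e^g\,z_t\otimes z_t\,d\kappa\,dt-|M|-\tfrac12|Q| .$$

Optimizing over $\phi$ and $g$ gives $\mathcal R_0=\mathcal S+|M|+\frac12|Q|$. Together with Lemma 2.2(ii), this proves (a). ∎

### 6.3 Proof of Theorem 2.5(b)

Put $r_i=\sum_jJ_{ij}$ and $\operatorname{Ent}(v)=\int(v\log v-v)\,dx$. For each sign, define

$$\mathcal D_i^\pm=\inf\Big\{\frac1{4D_i}\iint|b|^2u_i:\ \partial_tu_i+r_i=\pm D_i\Delta u_i-\operatorname{div}(bu_i)\Big\}.$$

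The transport term of $\mathcal A$ is $\sum_i\mathcal D^+_i$.

By approximation in the supremum norm, we may restrict the supremum in (a) to $z_i=e^{\psi_i}$ with $\psi_i$ smooth. Then $V_i=\partial_t\psi_i-D_i\Delta\psi_i-D_i|\nabla\psi_i|^2$. The supremum over $\psi_i$ is quadratic, and by the Riesz representation theorem it equals $\mathcal D_i^-$. Thus

$$
\begin{aligned}
\mathcal R={}&\sum_i\Big(\int\big(\bar u_i-u_i(0)\log\bar u_i\big)+\operatorname{Ent}(u_i(T))+\mathcal D_i^-\Big)\\
&+\frac12\sum_{i,j}\iint\Big(J_{ij}\log\frac{J_{ij}}{\kappa_{ij}}-J_{ij}+\kappa_{ij}u_iu_j\Big).
\end{aligned}\tag{6.1}
$$

Assume that $\mathcal A$ or $\mathcal R$ is finite. We claim that $r_i\log r_i$ and $r_i\log u_i$ are integrable, and that

$$\mathcal D_i^+-\mathcal D_i^-=\operatorname{Ent}(u_i(T))-\operatorname{Ent}(u_i(0))+\iint r_i\log u_i,\tag{6.2}$$

with all terms finite. Substituting (6.2) into (6.1) then gives $\mathcal R=\mathcal A$.

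Drop the index $i$. Use the sign $+$ if $\mathcal A<\infty$ and the sign $-$ otherwise, and take an admissible $b$ with $\iint|b|^2u<\infty$. A superscript $\eta$ denotes spatial mollification. For $0<\delta\le1$,

$$\Big[\operatorname{Ent}(u^\eta_t+\delta)\Big]_0^T+\iint r^\eta\log(u^\eta+\delta)=\mp D\,G+\iint\frac{(bu)^\eta\cdot\nabla u^\eta}{u^\eta+\delta},\tag{6.3}$$

where $G=\iint|\nabla u^\eta|^2/(u^\eta+\delta)$. The last term of (6.3) has modulus at most $\frac D2G+\frac1{2D}\iint|b|^2u$.

We shall use the following fact. If $r\in L\log L$, then $\iint r^\eta\log(u^\eta+\delta)$ is bounded above uniformly, and it converges to $\iint r\log(u+\delta)$ as $\eta\to0$. This follows from $r\log^+v\le r\log^+r+v$, Jensen's inequality and uniform integrability.

*The case $\mathcal A<\infty$.* Take $\delta=1$ in (6.3). By Fatou's lemma, $r_i\log^+u_i$ is integrable for every $i$. The reaction term of $\mathcal A$ is finite, so $J_{ij}\in L\log L$. It follows that $J_{ij}\log(u_iu_j)$ is integrable. Since the positive parts of its two summands are integrable, so are the negative parts. Hence $r_i\log u_i\in L^1$. Returning to (6.3), we obtain bounds on $G$ and on $\operatorname{Ent}(u_T^\eta+\delta)$ as $\eta\to0$ and then $\delta\to0$.

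*The case $\mathcal R<\infty$.* By (6.1), $r\in L\log L$ and $\operatorname{Ent}(u_T)<\infty$. Then (6.3) bounds $G$ and $\operatorname{Ent}(u_0^\eta+\delta)$ from above, and $\iint r^\eta\log(u^\eta+\delta)$ from below. All three bounds are uniform in $\eta$ and $\delta$. Hence $r\log u\in L^1$.

In both cases, lower semicontinuity shows that $\iint|\nabla u|^2/u$ and the two endpoint entropies are finite. The squares of $\nabla u^\eta/\sqrt{u^\eta+\delta}$ and $(bu)^\eta/\sqrt{u^\eta+\delta}$ are dominated by $(|\nabla u|^2/u)^\eta$ and $(|b|^2u)^\eta$. So we may let $\eta\to0$ and then $\delta\to0$ in (6.3):

$$\operatorname{Ent}(u_T)-\operatorname{Ent}(u_0)+\iint r\log u=\mp D\iint\frac{|\nabla u|^2}u+\iint b\cdot\nabla u .$$

The relation $b_-=b_+-2D\nabla u/u$ is a bijection between the finite-energy drifts admissible for the two signs. By the last identity, $\frac1{4D}\iint(|b_+|^2-|b_-|^2)u$ equals the right side of (6.2), whichever drift is chosen. Taking infima proves (6.2), and with it Theorem 2.5. ∎

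## References

[AKLP] L. Andreis, W. König, H. Langhammer and R. I. A. Patterson. Spatial particle processes with coagulation: Gibbs-measure approach, gelation and Smoluchowski equation. arXiv:2401.06668.

[BGSS] T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella. Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations. *Ann. of Math.* 198 (2023).

[BL] T. Bodineau and M. Lagouge. Large deviations of the empirical currents for a boundary-driven reaction diffusion model. *Ann. Appl. Probab.* 22 (2012).

[BFW] A. Budhiraja, W.-T. Fan and R. Wu. Large deviations for Brownian particle systems with killing. *J. Theoret. Probab.* 31 (2018).

[CF1] Z.-Q. Chen and W.-T. Fan. Hydrodynamic limits and propagation of chaos for interacting random walks in domains. *Ann. Appl. Probab.* 27 (2017), 1299–1371. arXiv:1311.2325.

[CF2] Z.-Q. Chen and W.-T. Fan. Systems of interacting diffusions with partial annihilation through membranes. *Ann. Probab.* 45 (2017), 100–146.

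[CF3] Z.-Q. Chen and W.-T. Fan. Fluctuation limit for interacting diffusions with partial annihilations through membranes. *J. Stat. Phys.* 164 (2016), 890–936.

[DG] D. A. Dawson and J. Gärtner. Large deviations from the McKean–Vlasov limit for weakly interacting diffusions. *Stochastics* 20 (1987).

[DZ] A. Dembo and O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.

[EK] V. Elgart and A. Kamenev. Rare event statistics in reaction-diffusion systems. *Phys. Rev. E* 70 (2004), 041106.

[FG] B. Fehrman and B. Gess. Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift. *Invent. Math.* 234 (2023).

[FK] A. Frieze and R. Kannan. Quick approximation to matrices and applications. *Combinatorica* 19 (1999).

[GLPS] F. Golse, P.-L. Lions, B. Perthame and R. Sentis. Regularity of the moments of the solution of a transport equation. *J. Funct. Anal.* 76 (1988).

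[He] D. Heydecker. Large deviations of Kac's conservative particle system and energy nonconserving solutions to the Boltzmann equation: a counterexample to the predicted rate function. *Ann. Appl. Probab.* 33 (2023).

[JPPS] M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin. The replica symmetric solution for hypergraph independent sets in the critical regime. arXiv:2610.10433.

[JLV] G. Jona-Lasinio, C. Landim and M. E. Vares. Large deviations for a reaction diffusion model. *Probab. Theory Related Fields* 97 (1993).

[KOV] C. Kipnis, S. Olla and S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. *Comm. Pure Appl. Math.* 42 (1989).

[KW] D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. *Discrete Math.* 41 (1982).

[LG] J.-F. Le Gall. Some properties of planar Brownian motion. *Lecture Notes in Math.* 1527, Springer, 1992.

[MT] K. Matthies and F. Theil. Validity and failure of the Boltzmann approximation of kinetic annihilation. *J. Nonlinear Sci.* 20 (2010).

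[Sp] F. Spitzer. Electrostatic capacity, heat flow, and Brownian motion. *Z. Wahrsch. Verw. Gebiete* 3 (1964).

[Sz] A.-S. Sznitman. Propagation of chaos for a system of annihilating Brownian spheres. *Comm. Pure Appl. Math.* 40 (1987), 663–690.
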